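\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\title[Non-recurrence via generating functions]
{Non-recurrence of Hamiltonian diffeomorphisms via generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
It has been asked whether the iterates of a non-trivial Hamiltonian diffeomorphism of $\R^{2n}$ with compact support, or of a closed symplectically aspherical manifold, can accumulate at the identity. We show that in $\R^{2n}$ they cannot, either in the Hofer metric or uniformly. More precisely, the lower limit of the Hofer norms of the iterates is at least $\frac{1}{2n}$ times the Viterbo spectral invariant of any one of them. We obtain the same answer on closed symplectically aspherical manifolds whose symplectic form has a bounded primitive on the universal cover, and for strongly non-degenerate maps of tori. The main tool is the $\Z_p$-equivariant theory of generating functions that Fraser, Sandon and Zhang developed for contact non-squeezing, applied with a prime $p$ close to a return time.
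\end{abstract}

\maketitle

\section{Introduction}

Equip $\R^{2n}$ with its standard symplectic form, and let $\Ham_c(\R^{2n})$ be the group of time-1 maps of compactly supported Hamiltonian functions. The Hofer norm of an element $\varphi$ of this group is
\[
\lVert \varphi \rVert = \inf \int_0^1 \big( \max K_t - \min K_t \big) \, dt \,,
\]
where the infimum is over all compactly supported $K$ generating $\varphi$. The same formula defines a norm on the Hamiltonian group $\Ham(M)$ of a closed symplectic manifold. We call $\varphi$ \emph{recurrent} for a given metric if $\varphi^{k_i} \to \id$ for some sequence $k_i \to \infty$. Such maps are also known as approximate identities, or as rigid maps.

An irrational rotation of $S^2$ is recurrent for every reasonable metric, and every pseudo-rotation of $\mathbb{C}P^n$ is recurrent for the spectral norm \cite{GG18}. In contrast, one expects the identity to be the only recurrent element of $\Ham_c(\R^{2n})$, and of $\Ham(M)$ if $M$ is \emph{symplectically aspherical}, i.e.\ if $\omega$ and $c_1$ vanish on $\pi_2(M)$. This question, which is usually attributed to Polterovich, is discussed for the $C^0$-metric and for the spectral norm by Ginzburg and G\"urel \cite{GG19}.

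Several special cases are known. The answer for the $C^0$-metric in the plane and on surfaces of genus at least two follows from the work of Kolev and P\'erou\`eme \cite{KP}. Polterovich \cite{Pol} excluded torsion and $C^1$-recurrence when $\pi_2(M) = 0$. In $\R^{2n}$, maps generated by non-negative Hamiltonians are covered by the monotonicity of Viterbo's spectral invariants \cite{Viterbo}. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} used hyperbolic periodic points to exclude recurrence for $C^\infty$-generic maps; see also the survey \cite{CGGM}, and \cite{AS} for recent work on spectral rigidity and invariant sets. Shelukhin \cite{Sh-HS} ruled out actions of the $p$-adic integers, whose generators are recurrent along the powers of a single prime. To our knowledge, without a hypothesis on the map or on the return times $k_i$, the question was open already in $\R^4$.

We settle it in $\R^{2n}$. Denote by $c(\varphi; \F) \geq 0$ the upper Viterbo spectral invariant of $\varphi$ over a field $\F$, whose definition is recalled in Section~\ref{section: gf}. The numbers $c(\varphi; \F)$ and $c(\varphi^{-1}; \F)$ vanish simultaneously only for $\varphi = \id$.

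\begin{thm}[Non-recurrence in $\R^{2n}$]\label{theorem: main}
For every $\varphi \in \Ham_c(\R^{2n})$ we have
\[
\liminf_{k \to \infty} \, \lVert \varphi^k \rVert \;\geq\; \frac{1}{2n} \, \sup_{s \in \Z} \, c(\varphi^s; \Q) \,.
\]
If $\varphi \neq \id$ then $\varphi$ is recurrent neither for the Hofer metric nor for the $C^0$-metric.
\end{thm}

Thus every cyclic subgroup of $\Ham_c(\R^{2n})$ is discrete in both metrics. Moreover, once an iterate has reached a certain spectral distance from the identity, all late iterates stay at a comparable Hofer distance, with a constant that depends only on the dimension.

For a closed connected symplectically aspherical manifold $M$ of dimension $2n$, let $\gamma(\varphi; \F)$ be the spectral norm over $\F$, and set
\[
\overline{\gamma}(\varphi) = \sup_{p \text{ odd prime}} \gamma(\varphi; \F_p) \,.
\]
This quantity is bounded above by the Hofer norm, and is small for $C^0$-small maps (see Section~\ref{section: closed}). A map that is not recurrent for $\overline{\gamma}$ is therefore not recurrent for the Hofer metric or the $C^0$-metric.

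\begin{thm}\label{theorem: closed}
Let $(M, \omega)$ be closed, connected and symplectically aspherical, and suppose that the lift of $\omega$ to the universal cover has a bounded primitive. Then for every $\varphi \in \Ham(M)$ we have
\[
\liminf_{k \to \infty} \, \overline{\gamma}(\varphi^k) \;\geq\; \frac{1}{4n} \, \sup_{s \geq 1} \, \gamma(\varphi^s; \Q) \,.
\]
In particular, only the identity is recurrent for $\overline{\gamma}$, for the Hofer metric or for the $C^0$-metric.
\end{thm}

The hypotheses hold for negatively curved symplectic manifolds, for compact quotients of Hermitian symmetric spaces of non-compact type, and for products of such manifolds \cite{Gromov}. They fail for tori, which are covered by the next result. We call $\varphi$ \emph{strongly non-degenerate} if all the contractible fixed points of all its iterates are non-degenerate.

\begin{thm}\label{theorem: tori}
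Let $(M, \omega)$ be closed, connected and symplectically aspherical with torsion first Chern class, for instance a symplectic torus. No strongly non-degenerate $\varphi \in \Ham(M)$ is recurrent for $\overline{\gamma}$, for the Hofer metric or for the $C^0$-metric.
\end{thm}

\begin{rmk}
Our results fall short of the full question in two ways. First, they do not cover all closed aspherical manifolds. For instance degenerate maps of tori are left open, because there the action of a contractible $j$-periodic orbit may grow like $j^2$. Second, our primes vary with the return time, so we do not exclude recurrence for the spectral norm over one fixed field.
\end{rmk}

The proof is based on the construction by which Fraser, Sandon and Zhang \cite{FSZ} obtained contact non-squeezing at large scale. From a generating function $F$ of $\varphi$ they form, by a composition formula of Allais \cite{Allais}, a generating function $F^{\sharp p}$ of $\varphi^p$ that is invariant under a cyclic permutation of the variables. They then take the $\Z_p$-equivariant homology of its sublevel sets. For a ball of radius $R$ they find that the equivariant class of degree $2nl$, $l < p$, survives on an action interval of length $l \pi R^2$, although each ordinary class survives only for $\pi R^2$. A long-lived equivariant class is thus assembled from many short-lived ordinary ones, and the degree changes at each step. We use this mechanism in the opposite direction. If an equivariant class is known to live long and has few degrees at its disposal, then some ordinary class must live long as well.

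To make this precise, write $V^a(\varphi)$ for the cohomology of the domain of a generating function of $\varphi$ relative to its sublevel set at $a$. For $a \leq a'$ there is a homomorphism $V^{a'}(\varphi) \to V^a(\varphi)$. We say that $\varphi$ is \emph{$\epsilon$-short above $A$} if this homomorphism vanishes whenever $a > A$ and $a' \geq a + \epsilon$ are not in the action spectrum. Our main estimate (Proposition~\ref{proposition: main estimate}) is that, for an odd prime $p$,
\begin{equation}\label{equation: main estimate}
\varphi^p \text{ is $\epsilon$-short above $A$ over $\F_p$}
\quad \Longrightarrow \quad
p \, c(\varphi; \F_p) \leq A + (2np + 1) \, \epsilon \,.
\end{equation}
A return time need not be prime, and \eqref{equation: main estimate} has no evident analogue for composite iterates. However, the threshold $A$ enters \eqref{equation: main estimate} with coefficient $1$ rather than $p$. This leaves room to move from a return time to a nearby prime. The cost of doing so is given by Proposition~\ref{proposition: short}: over any field,
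\begin{equation}\label{equation: short}
\lVert \psi \rVert < \epsilon \ \text{ and all actions of $\chi$ are at most $A$}
\quad \Longrightarrow \quad
\psi \circ \chi \text{ is $\epsilon$-short above $A$} \,.
\end{equation}

Theorem~\ref{theorem: main} follows from these two statements. Fix $s \geq 1$ and $\epsilon > \liminf \lVert \varphi^k \rVert$, so that $\lVert \varphi^k \rVert < \epsilon$ for infinitely many $k$. For such a $k$, let $p$ be the smallest prime with $ps > k$, and write $ps = k + j$. By the prime number theorem the ratio of consecutive primes tends to $1$, and so
\begin{equation}\label{equation: primes}
p \to \infty \quad \text{and} \quad \frac{j}{p} \to 0 \qquad \text{as } k \to \infty \,.
\end{equation}
The actions of the fixed points of $\varphi^j$ are at most $Cj$, where $C$ depends only on $\varphi$ (see \eqref{equation: linear action}). By \eqref{equation: short}, the map $(\varphi^s)^p = \varphi^k \circ \varphi^j$ is $\epsilon$-short above $Cj$. Applying \eqref{equation: main estimate} to $\varphi^s$ we get
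\[
c(\varphi^s; \F_p) \leq C \, \frac{j}{p} + \Big( 2n + \frac{1}{p} \Big) \, \epsilon \,.
\]
Let $k \to \infty$. The lower limit of the left hand side is at least $c(\varphi^s; \Q)$ by Lemma~\ref{lemma: fields}, hence $c(\varphi^s; \Q) \leq 2n \epsilon$. Negative values of $s$ are treated by replacing $\varphi$ with $\varphi^{-1}$, which does not change the Hofer norms of the iterates. This proves the inequality in Theorem~\ref{theorem: main}, and with it non-recurrence for the Hofer metric. For the $C^0$-metric we use Hofer's inequality \cite{Hofer}
\[
\lVert \psi \rVert \leq C_0 \, \diam (\supp \psi) \, \sup_{z} \lvert \psi(z) - z \rvert \,,
\qquad \psi \in \Ham_c(\R^{2n}) \,,
\]
where $C_0$ is a universal constant. Since all iterates of $\varphi$ are supported in $\supp \varphi$, it shows that $C^0$-recurrence implies Hofer recurrence.

The idea of comparing the filtered homologies of $\varphi$ and $\varphi^p$ by Smith theory and power operations is due to Seidel \cite{Seidel}, Shelukhin and Zhao \cite{ShZ} and Shelukhin \cite{Sh-HZ}, and was brought to generating functions by Allais \cite{Allais}. The closest precedent for our use of it is \cite{Sh-HS}, where it obstructs $p$-adic actions. The counting argument behind \eqref{equation: main estimate} is a form of Kelly's lemma on compositions of maps that vanish in homology \cite{Kelly}. What we add is the estimate with a threshold, and the passage from arbitrary return times to primes that it permits.

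Section~\ref{section: gf} recalls what we need about generating functions and proves \eqref{equation: short}. Section~\ref{section: counting} contains the counting argument. In Section~\ref{section: estimate} we apply it to $F^{\sharp p}$ and obtain \eqref{equation: main estimate}, which completes the proof of Theorem~\ref{theorem: main}. Section~\ref{section: closed} transfers the argument to Floer cohomology and proves Theorems~\ref{theorem: closed} and~\ref{theorem: tori}.

\section{Generating functions}\label{section: gf}

Our conventions are those of \cite[Section 2]{FSZ}. The graph of $\varphi \in \Ham_c(\R^{2n})$ is identified with a Lagrangian submanifold of $T^{\ast}\R^{2n}$, and then compactified to one of $T^{\ast}S^{2n}$, where $S^{2n} = \R^{2n} \cup \{\infty\}$. By a \emph{generating function} of $\varphi$ we mean a generating function
\[
F: E = S^{2n} \times \R^N \to \R
\]
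of this submanifold that has critical value $0$ over $\infty$ and is quadratic at infinity. The last condition means that the fibre derivative of $F - F_{\infty}$ is bounded for some non-degenerate quadratic form $F_{\infty}$ on $\R^N$. We denote the index of $F_{\infty}$ by $\iota$. The function $F$ is \emph{special} if it equals $F_{\infty}$ outside a compact subset of $\R^{2n} \times \R^N$. We use the following standard facts.

\begin{itemize}
\item[(i)]
Every smooth path $\{\varphi_t\}_{t \in [0,1]}$ in $\Ham_c(\R^{2n})$ has a smooth family $F_t$ of special generating functions, all equal to the same quadratic form outside the same compact set \cite[Lemma 2.10]{FSZ}. If $K_t$ is the compactly supported Hamiltonian of the path, then at the critical point of $F_t$ corresponding to a fixed point $z$ of $\varphi_t$ the time derivative $\dot{F}_t$ equals $K_t(z)$ (the Hamilton--Jacobi equation, see \cite{Viterbo, Traynor}).

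\item[(ii)]
Two generating functions of $\varphi$ agree after stabilization and a fibre preserving diffeomorphism \cite{Viterbo, Theret}.

\item[(iii)]
The critical values of $F$ are the actions of the fixed points of $\varphi$. The action of a fixed point $z$ is $\sigma(z)$, where $\sigma$ is the compactly supported primitive of $\varphi^{\ast}\lambda_0 - \lambda_0$ and $\lambda_0$ is the standard Liouville form \cite[Proposition 2.5]{FSZ}.
\end{itemize}

The primitive associated to $\varphi^j$ is $\sum_{i=0}^{j-1} \sigma \circ \varphi^i$. The action $\mathcal{A}_{\varphi^j}(z)$ of any fixed point of $\varphi^j$ therefore satisfies
\begin{equation}\label{equation: linear action}
\lvert \mathcal{A}_{\varphi^j}(z) \rvert \leq C j \,, \qquad C = \max \lvert \sigma \rvert \,.
\end{equation}

For a field $\F$ and $a$ outside the action spectrum we set
\[
V^a(\varphi) = H^{\ast + \iota} \big( E, \{F \leq a\}; \F \big) \,.
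\]
By (ii), these groups and the homomorphisms $V^{a'}(\varphi) \to V^a(\varphi)$, $a \leq a'$, do not depend on $F$ up to isomorphism. They are the cohomological version of Traynor's groups \cite{Traynor}. For $a$ below the spectrum we write $E^{-\infty}$ for $\{F \leq a\}$ and $V^{-\infty}(\varphi)$ for $V^a(\varphi)$. The Thom isomorphism identifies $V^{-\infty}(\varphi)$ with $H^{\ast}(S^{2n}; \F)$. Let $\mu \in H^{2n + \iota}(E, E^{-\infty})$ correspond to the orientation class. Viterbo's invariant is
\[
c(\varphi; \F) = \sup \big\{\, a \;\big\lvert\; \mu \text{ is in the image of } V^a(\varphi) \to V^{-\infty}(\varphi) \,\big\} \,.
\]
Equivalently, it is the supremum of the levels $a$ for which $\mu$ restricts to zero on $(\{F \leq a\}, E^{-\infty})$. It is non-negative, and $c(\varphi; \F) + c(\varphi^{-1}; \F) > 0$ unless $\varphi = \id$ \cite{Viterbo}.

\begin{lemma}\label{lemma: fields}
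We have $c(\varphi; \Q) \leq \liminf_{p \to \infty} c(\varphi; \F_p)$.
\end{lemma}

\begin{proof}
Let $a < c(\varphi; \Q)$ be a regular value of $F$. The pair $(\{F \leq a\}, E^{-\infty})$ has finitely generated homology, and the integral class $\mu$ restricts on it to a class that vanishes rationally. This restriction is thus a torsion class, and its reduction modulo $p$ vanishes for every $p$ that does not divide its order. For these primes $c(\varphi; \F_p) \geq a$.
\end{proof}

The next proposition is a consequence of the stability of barcodes in the Hofer metric. We give a direct proof.

\begin{prop}\label{proposition: short}
Let $\psi, \chi \in \Ham_c(\R^{2n})$. If $\lVert \psi \rVert < \epsilon$ and all actions of fixed points of $\chi$ are at most $A$, then $\psi \circ \chi$ is $\epsilon$-short above $A$ over every field.
\end{prop}

\begin{proof}
Choose a Hamiltonian $K_t$ whose flow $\{\psi_t\}$ ends at $\psi$, and smooth functions of $t$ with
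\[
m(t) < m'(t) < \min K_t \leq 0 \leq \max K_t < M'(t) < M(t)
\]
and $\int_0^1 (M - m) \, dt < \epsilon$. Let $F_t$ be a family of special generating functions of $\psi_t \circ \chi$ as in (i). Take a smooth family of functions $b_t: \R \to [m(t), M(t)]$ with $b_t$ equal to the identity on $[m'(t), M'(t)]$. By (i), the function $b_t(\dot{F}_t) - \dot{F}_t$ vanishes near the critical points of $F_t$ and outside a compact set. Hence
\[
X_t = \big( b_t(\dot{F}_t) - \dot{F}_t \big) \, \frac{\nabla F_t}{\lVert \nabla F_t \rVert^2}
\]
is a smooth compactly supported vector field. Its flow $\{\theta_t\}$ satisfies
\[
\frac{d}{dt} \, (F_t \circ \theta_t) = b_t(\dot{F}_t) \circ \theta_t \in [m(t), M(t)] \,.
\]
With $F' = F_1 \circ \theta_1$ we thus have $F_0 + \int m \leq F' \leq F_0 + \int M$, and so for $a' \geq a + \epsilon$
\[
\{F' \leq a\} \subset \Big\{ F_0 \leq a - \int m \Big\} \subset \{F' \leq a'\} \,.
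\]
It follows that $V^{a'}(\psi \circ \chi) \to V^a(\psi \circ \chi)$ factors through the cohomology of $E$ relative to the middle set. If $a > A$ then the level $a - \int m$ is larger than all the critical values of $F_0$, and this cohomology is zero.
\end{proof}

\section{A counting lemma for \texorpdfstring{$\Z_p$}{Zp}-equivariant cohomology}\label{section: counting}

Fix an odd prime $p$. All coefficients in this section and the next are in $\F_p$. The cohomology of the group $\Z_p = \Z / p\Z$ has one generator $e_i$ in each degree $i \geq 0$, and $e_{2i} = u^i$ for a polynomial class $u$.

By a \emph{Borel complex} we mean a cochain complex $(C, d)$ that is bounded below, together with a differential $d_{\Z_p}$ of degree one on $\bigoplus_{i \geq 0} C \otimes e_i$ such that
\[
d_{\Z_p}(x \otimes e_i) \in \pm \, dx \otimes e_i + \bigoplus_{l > i} C \otimes e_l \,.
\]
We write $H^{\ast}(C)$ and $H^{\ast}_{\Z_p}(C)$ for the cohomologies of $d$ and $d_{\Z_p}$. A \emph{morphism} is a chain map $f$ such that $f \otimes \id$ commutes with $d_{\Z_p}$. Using the standard periodic resolution of $\F_p$, the singular cochains of a pair of $\Z_p$-spaces form a Borel complex, which computes the equivariant cohomology of the pair. Equivariant maps of pairs induce morphisms.

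\begin{lemma}\label{lemma: counting}
Consider morphisms of Borel complexes
\[
C_L \longrightarrow C_{L-1} \longrightarrow \cdots \longrightarrow C_0 \longrightarrow C'
\]
and integers $m$ and $m_0$. Suppose that
\begin{itemize}
\item[(a)] each $C_l \to C_{l-1}$, $1 \leq l \leq L$, induces zero on $H^d$ for all $d \leq m$;
\item[(b)] $H^d(C') = 0$ for all $d < m_0$;
\item[(c)] the composition $H^m_{\Z_p}(C_L) \to H^m_{\Z_p}(C')$ is not zero.
\end{itemize}
Then $L \leq m - m_0$.
\end{lemma}

\begin{proof}
For a Borel complex $C$, let $\mathcal{F}^i \subset H^m_{\Z_p}(C)$ consist of the classes represented by cocycles in $\bigoplus_{l \geq i} C \otimes e_l$. Morphisms preserve this filtration. We have $\mathcal{F}^0 = H^m_{\Z_p}(C)$, and $\mathcal{F}^i = 0$ for large $i$ because $C$ is bounded below.

A cocycle representing a class in $\mathcal{F}^i$ has the form $x \otimes e_i$ plus higher terms, where $x$ is a $d$-cocycle of degree $m - i$. If $x = dy$ then, by subtracting $\pm d_{\Z_p}(y \otimes e_i)$, we see that the class lies in $\mathcal{F}^{i+1}$. This has two consequences. By (a), each morphism $C_l \to C_{l-1}$ sends $\mathcal{F}^i$ into $\mathcal{F}^{i+1}$, so the composition in (c) takes values in $\mathcal{F}^L$. By (b), in $H^m_{\Z_p}(C')$ we have $\mathcal{F}^i = \mathcal{F}^{i+1}$ for all $i > m - m_0$, and hence $\mathcal{F}^i = 0$ for all these $i$. Thus (c) forces $L \leq m - m_0$.
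\end{proof}

\section{\texorpdfstring{$\Z_p$}{Zp}-invariant generating functions and the spectral invariant}\label{section: estimate}

Let $F: E \to \R$ be a special generating function of $\varphi \in \Ham_c(\R^{2n})$, and let $p$ be an odd prime. Write $z_i = (x_i, y_i) \in \R^{2n}$, with indices taken modulo $p$. By \cite[Proposition 3.1]{FSZ}, the function
\[
F^{\sharp p}(z_1, \dots, z_p, \zeta_1, \dots, \zeta_p)
= \sum_{i=1}^p F \Big( \frac{z_i + z_{i+1}}{2}, \zeta_i \Big) + Q(z_1, \dots, z_p) \,,
\]
where
\[
Q(z_1, \dots, z_p) = \frac{1}{2} \sum_{i=1}^p \langle x_i, y_{i+1} - y_{i-1} \rangle \,,
\]
generates the graph of $\varphi^p$ over $\R^{2n}$, with base variable $z_1$. It vanishes at the critical points that correspond to points outside the support of $\varphi$.

The form $Q$ does not change if the same vector is added to all the $z_i$. Since $p$ is odd, its restriction to
\[
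W = \Big\{\, (w_1, \dots, w_p) \in \R^{2np} \;\Big\lvert\; \sum_i w_i = 0 \,\Big\}
\]
is a non-degenerate pairing between the $x$ and the $y$ variables, and so has index $n(p-1)$. As in \cite[Proposition 3.3]{FSZ}, we write $z_i = z + w_i$ with $w \in W$ and compactify in the barycentre $z$. Thus we set $E_p = S^{2n} \times W \times \R^{Np}$ and define continuous maps
\[
\pi_i: E_p \to E \,, \quad
\pi_i(z, w, \zeta) = \Big( z + \frac{w_i + w_{i+1}}{2}, \zeta_i \Big) \,,
\]
where $\infty$ is fixed by translations. Then $F^{\sharp p}$ extends to the function
\begin{equation}\label{equation: S}
S: E_p \to \R \,, \quad S = \sum_{i=1}^p F \circ \pi_i + Q(w) \,.
\end{equation}
The group $\Z_p$ acts on $E_p$ by permuting the $w_i$ and the $\zeta_i$ cyclically. The function $S$ is invariant, and $\pi = (\pi_1, \dots, \pi_p): E_p \to E^p$ is equivariant. The fixed point set $\{w = 0, \ \zeta_1 = \dots = \zeta_p\}$ is a copy of $E$, on which $S$ equals $pF$ and $\pi$ is the diagonal map $\Delta$. We put
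\[
m_0 = p \, \iota + n(p-1) \,.
\]

\begin{lemma}\label{lemma: identification}
For $a$ outside the action spectrum of $\varphi^p$ there are isomorphisms $H^{\ast + m_0}(E_p, \{S \leq a\}) \cong V^a(\varphi^p)$, compatible with the change of $a$.
\end{lemma}

\begin{proof}
The homeomorphism $h(z, w, \zeta) = (z + w_1, w, \zeta)$ of $E_p$ replaces the barycentre by $z_1$. Over $\R^{2n}$ the function $S \circ h^{-1}$ is therefore $F^{\sharp p}$, up to a fibre preserving change of variables. Since $F - F_{\infty}$ has compact support in $\R^{2n} \times \R^N$, this function agrees with $Q \oplus F_{\infty}^{\oplus p}$ near every point over $\infty$, and the difference of the two has bounded fibre derivative. Hence $S \circ h^{-1}$ is a generating function of $\varphi^p$, whose quadratic form at infinity has index $m_0$.
\end{proof}

The long-lived equivariant class will be a Steenrod power. We recall the construction from \cite[Chapter VII]{SE}. For an open subset $U$ of $E$, let $U^{(p)} \subset E^p$ be the set of $p$-tuples with at least one entry in $U$. A class $\alpha \in H^q(E, U)$ has an external power
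\[
P(\alpha) \in H^{pq}_{\Z_p}\big(E^p, U^{(p)}\big) \,.
\]
Its restriction to the diagonal, an element of $H^{\ast}(E, U) \otimes H^{\ast}(B\Z_p)$, has the form
\begin{equation}\label{equation: Steenrod}
\Delta^{\ast} P(\alpha) = \kappa \, \alpha \otimes u^{q(p-1)/2} + \sum_i \alpha_i \otimes e_i \,,
\qquad \kappa \neq 0 \,, \quad \deg \alpha_i > q \,.
\end{equation}

\begin{lemma}\label{lemma: long class}
For every $b < c(\varphi; \F_p)$ there is a class
\[
\beta \in H^{m_0 + 2np}_{\Z_p}\big(E_p, \{S < pb\}\big)
\]
whose image in $H^{\ast}_{\Z_p}(E_p, \{S \leq -R\})$ is non-zero for all large $R$.
\end{lemma}

\begin{proof}
Let $U = \{F < b\}$ and $q = 2n + \iota$. By the definition of $c(\varphi; \F_p)$, there is a class $\alpha \in H^q(E, U)$ that maps to $\mu \in H^q(E, E^{-\infty})$.

Choose a $\Z_p$-invariant maximal negative subspace $W^-$ of $Q$ in $W$. The pair $(W, \{Q < 0\})$ is equivariantly homotopy equivalent to $(W^-, W^- \smallsetminus \{0\})$. There are no non-zero fixed vectors in $W$, so $W^-$ is a sum of planes that $\Z_p$ rotates with non-zero weights. Consequently there is an equivariant Thom class
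\[
\tau \in H^{n(p-1)}_{\Z_p}\big(W, \{Q < 0\}\big) \,,
\]
whose restriction to the origin is the Euler class $\kappa' u^{n(p-1)/2}$, where $\kappa' \neq 0$ is the product of the weights. We pull $\tau$ back to $E_p$.

If $F \circ \pi_i \geq b$ for all $i$ and $Q \geq 0$, then $S \geq pb$ by \eqref{equation: S}. In other words,
\[
\{S < pb\} \subset \pi^{-1}\big(U^{(p)}\big) \cup \{Q < 0\} \,.
\]
Both sets on the right are open and invariant. The cup product
\[
\beta = \pi^{\ast} P(\alpha) \smile \tau
\]
thus defines an equivariant class relative to $\{S < pb\}$, of degree $pq + n(p-1) = m_0 + 2np$.

For large $R$, the pair $(E_p, \{S \leq -R\})$ meets the fixed point set in $(E, E^{-\infty})$. The group $H^{\ast}(E, E^{-\infty})$ vanishes in degrees larger than $q$, so by \eqref{equation: Steenrod} the restriction of $\beta$ to this pair is
\[
\kappa \kappa' \, \mu \otimes u^{(q + n)(p-1)/2} \neq 0 \,. \qedhere
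\]
\end{proof}

We can now prove \eqref{equation: main estimate}, the last step in the proof of Theorem~\ref{theorem: main}.

\begin{prop}\label{proposition: main estimate}
If $p$ is an odd prime and $\varphi^p$ is $\epsilon$-short above $A$ over $\F_p$, then
\[
p \, c(\varphi; \F_p) \leq A + (2np + 1) \, \epsilon \,.
\]
\end{prop}

\begin{proof}
Put $L = 2np + 1$ and suppose that the inequality fails. Then there are $b < c(\varphi; \F_p)$ and $a_0 > A$ with $a_0 + L \epsilon < pb$. The action spectrum of $\varphi^p$ has measure zero, so we may assume that it contains none of the levels $a_l = a_0 + l \epsilon$. For a large $R$, consider the Borel complexes
\[
C_l = C^{\ast}\big(E_p, \{S \leq a_l\}\big) \quad (0 \leq l \leq L) \,,
\qquad
C' = C^{\ast}\big(E_p, \{S \leq -R\}\big) \,.
\]
We check the hypotheses of Lemma~\ref{lemma: counting} with $m = m_0 + 2np$. By Lemma~\ref{lemma: identification} and shortness, each morphism $C_l \to C_{l-1}$ is zero on ordinary cohomology. By the same lemma $H^{\ast}(C') \cong H^{\ast - m_0}(S^{2n})$, which vanishes in degrees below $m_0$. Finally, since $a_L < pb$, the class $\beta$ of Lemma~\ref{lemma: long class} gives an element of $H^m_{\Z_p}(C_L)$ with non-zero image in $H^m_{\Z_p}(C')$. We conclude that $L \leq 2np$, a contradiction.
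\end{proof}

\section{Closed symplectically aspherical manifolds}\label{section: closed}

Let $(M, \omega)$ be closed, connected and symplectically aspherical, of dimension $2n$. For a 1-periodic Hamiltonian $H$ with time-1 map $\varphi$ we denote by $H^k$ the Hamiltonian $k H_{kt}$, which generates $\varphi^k$, and by $\overline{H}$ the Hamiltonian $-H_{-t}$, which generates $\varphi^{-1}$. Hamiltonians with strongly non-degenerate time-1 map are $C^{\infty}$-dense, and we call them strongly non-degenerate as well.

For such an $H$, let $CF(H)$ be the Floer cochain complex of contractible orbits over a field $\F$. We grade it so that its cohomology is $H^{\ast}(M; \F)$, and we choose signs so that the differential increases the action. The orbits of action larger than $a$ span a subcomplex $CF^{>a}(H)$, whose cohomology we denote by $V^a(H)$. Let $c_+(H)$ and $c_-(H)$ be the suprema of the levels $a$ for which the image of $V^a(H)$ in $H^{\ast}(M)$ contains, respectively, the orientation class and the unit. We use the following known results.

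\begin{itemize}
\item[(i)]
The functions $c_{\pm}$ are 1-Lipschitz for the $C^0$-norm of $H$, and so extend to all Hamiltonians. They satisfy $c_+(\overline{H}) = -c_-(H)$. The spectral norm $\gamma(\varphi; \F) = c_+(H) - c_-(H)$ depends only on $\varphi$, is positive for $\varphi \neq \id$, and is at most $\lVert \varphi \rVert$ \cite{Schwarz}.

\item[(ii)]
If $k, j \geq 1$ and $\gamma(\varphi^k; \F) < \epsilon$, then for every $a$ the homomorphism $V^{a + \epsilon}(H^{k+j}) \to V^a(H^{k+j})$ factors, by degree preserving maps, through a group $V^{a''}(H^j)$ with $a'' > a - c_+(H^k)$. This is the interleaving of Kislev and Shelukhin \cite{KS}. The two maps are the pair-of-pants products with representatives of the unit for $\overline{H}^k$ and for $H^k$, of actions close to $-c_+(H^k)$ and $c_-(H^k)$.

\item[(iii)]
For every $\epsilon > 0$ there is $\delta > 0$ such that $d_{C^0}(\psi, \id) < \delta$ implies $\gamma(\psi; \F) < \epsilon$ \cite{BHS}. The number $\delta$ does not depend on $\F$. Indeed, the proof in \cite{BHS} passes to $\psi \times \psi^{-1}$, splits it into factors that are the identity on fixed open sets, and bounds the spectral norm of each factor through the action spectrum of its composition with the flow of a small Morse function. None of these choices involves the coefficients.
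\end{itemize}

By (i) and (iii), recurrence for the Hofer metric or the $C^0$-metric implies recurrence for $\overline{\gamma}$. We also have
\begin{equation}\label{equation: fields closed}
\lim_{p \to \infty} \gamma(\varphi; \F_p) = \gamma(\varphi; \Q) \,.
\end{equation}
Indeed, for non-degenerate $H$ the Floer complex is defined over $\Z$ and has finite rank, so the two norms agree for all but finitely many $p$. The general case follows from the Lipschitz property in (i), which is uniform in the field.

The role of Lemma~\ref{lemma: long class} is played by the equivariant pair-of-pants product, introduced by Seidel \cite{Seidel} for $p = 2$.

\begin{thm}[Shelukhin and Zhao \cite{ShZ}]\label{theorem: SZ}
Let $H$ be strongly non-degenerate, let $p$ be an odd prime and take $\F = \F_p$. Then $CF(H^p)$ has the structure of a Borel complex, with a differential that does not decrease the action. Let $-\infty \leq a \leq b < \infty$, with $pa$ and $pb$ outside the action spectrum of $H^p$. To every cocycle $x \in CF^{>b}(H)$ of degree $d$ the equivariant pair-of-pants product assigns a class
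\[
\mathcal{P}(x) \in H^{pd}_{\Z_p}\big(CF^{>pb}(H^p)\big) \,.
\]
If $x$ is non-zero in $V^a(H)$, then $\mathcal{P}(x)$ has non-zero image in $H^{pd}_{\Z_p}(CF^{>pa}(H^p))$.
\end{thm}

Here $\mathcal{P}(x)$ is the image of $x^{\otimes p}$ under the product. The last assertion combines two results of \cite{ShZ} on Tate cohomology, both valid in action windows: $x \mapsto x^{\otimes p}$ is injective on cohomology classes, and the product is an isomorphism.

\begin{prop}\label{proposition: main estimate closed}
Let $H$ be strongly non-degenerate and let $p$ be an odd prime. Suppose that, over $\F_p$, the homomorphism $V^{a + \epsilon}(H^p) \to V^a(H^p)$ vanishes for all $a > A$. Then $p \, c_+(H) \leq A + (2np + 1) \, \epsilon$ over $\F_p$.
\end{prop}

\begin{proof}
Put $L = 2np + 1$. If the inequality fails, choose $b < c_+(H)$ and $a_0 > A$ with $a_0 + L \epsilon < pb$ and $pb$ outside the action spectrum of $H^p$. There is a cocycle $x \in CF^{>b}(H)$ of degree $2n$ representing the orientation class. Take
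\[
C_l = CF^{> a_0 + l \epsilon}(H^p) \,, \qquad C' = CF(H^p) \,.
\]
By Theorem~\ref{theorem: SZ} with $a = -\infty$, the class $\mathcal{P}(x)$ gives an element of $H^{2np}_{\Z_p}(C_L)$ with non-zero image in $H^{2np}_{\Z_p}(C')$. Since $H^{\ast}(C') = H^{\ast}(M)$ vanishes in negative degrees, Lemma~\ref{lemma: counting} with $m = 2np$ and $m_0 = 0$ yields $L \leq 2np$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: closed}]
Let $H$ generate $\varphi$, and let $\lambda$ be a bounded primitive of the lift of $\omega$. A contractible $j$-periodic orbit lifts to a loop of length at most $j \max \lvert X_H \rvert$, and the symplectic area of any capping disk is the integral of $\lambda$ over this loop. There is therefore a constant $C$ such that all actions of $H^j$ and $\overline{H}^j$ are at most $Cj$ in absolute value. We can choose $C$ so that this holds also for all Hamiltonians $C^1$-close to $H$.

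Fix $s \geq 1$ and $\epsilon > \liminf \overline{\gamma}(\varphi^k)$. Take a large $k$ with $\overline{\gamma}(\varphi^k) < \epsilon$, let $p$ be the smallest prime with $ps > k$, and write $ps = k + j$. We work over $\F_p$ and claim that
\begin{equation}\label{equation: one side}
p \, c_+(H^s) \leq c_+(H^k) + Cj + (2np + 1) \, \epsilon \,.
\end{equation}
Both sides are continuous in $H$, and the condition $\gamma(\varphi^k; \F_p) < \epsilon$ is open. So in proving the claim we may assume that $H$ is strongly non-degenerate. For $a > c_+(H^k) + Cj$, the homomorphism $V^{a + \epsilon}(H^{ps}) \to V^a(H^{ps})$ factors by (ii) through $V^{a''}(H^j)$ with $a'' > Cj$, and this group is zero. Proposition~\ref{proposition: main estimate closed}, applied to $H^s$, gives \eqref{equation: one side}.

The same inequality holds for $\overline{H}$. Adding the two and using (i) we obtain
\[
p \, \gamma(\varphi^s; \F_p) \leq \epsilon + 2Cj + 2(2np + 1) \, \epsilon \,.
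\]
Now divide by $p$ and let $k \to \infty$. By \eqref{equation: primes} and \eqref{equation: fields closed} we get $\gamma(\varphi^s; \Q) \leq 4n \epsilon$.
\end{proof}

When the actions of periodic orbits are not linearly bounded, we separate the relevant classes from those of $\varphi^j$ by their degree instead.

\begin{proof}[Proof of Theorem~\ref{theorem: tori}]
Let $H$ generate $\varphi$. Since $c_1$ is torsion, a power of the complex determinant line bundle of $TM$ is trivial. In a fixed trivialization, the phase of a Lagrangian subspace transported by the linearized flow varies at bounded speed. The total variation of this phase along a contractible orbit determines its Conley--Zehnder index up to a bounded error. Hence there is a constant $C$ such that, for all $j \geq 1$,
\begin{equation}\label{equation: linear index}
CF(H^j) \text{ is concentrated in degrees } [-Cj, Cj] \,.
\end{equation}

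As $H^0(M) \neq 0$, there is a 1-periodic orbit $y$ of degree $0$. With a suitable sign convention for the mean index $\widehat{\mu}(y)$, non-degeneracy gives
\[
\big\lvert \deg(y^s) - n - s \, \widehat{\mu}(y) \big\rvert < n
\]
for all $s \geq 1$ \cite{SaZ}. Taking $s = 1$ shows that $\widehat{\mu}(y) < 0$. We can therefore fix $s$ such that $d_0 = \deg(y^s) \leq -2$.

Let $t$ be the action of $y^s$, and choose $\ell > 0$ such that $t$ is the only action of $H^s$ in $[t - 2\ell, t + 2\ell]$. The differential of $CF^{> t - \ell}(H^s) / CF^{> t + \ell}(H^s)$ vanishes, so over any field this quotient has non-zero cohomology in degree $d_0$. By the long exact sequence, either $V^{t - \ell}(H^s)$ is non-zero in degree $d_0$ or $V^{t + \ell}(H^s)$ is non-zero in degree $d_0 + 1$. The groups $V^a(H^s)$ are constant for $a$ in each of the intervals $(t - 2\ell, t)$ and $(t, t + 2\ell)$. Thus, over any field, for all $a < b$ in one of these two intervals there is a cocycle $x \in CF^{>b}(H^s)$ of degree $d \leq -1$ that is non-zero in $V^a(H^s)$.

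Let $\epsilon > \liminf \overline{\gamma}(\varphi^k)$, and choose a large $k$ and $ps = k + j$ as in the previous proof. By \eqref{equation: primes} we may assume that $p > Cj$. Over $\F_p$, take $a$, $b$ and $x$ as above, with $b - a \geq \ell$ and with $pa$ and $pb$ outside the action spectrum of $H^{ps}$. Set
\[
L = \lfloor p \ell / \epsilon \rfloor \,, \qquad
C_l = CF^{> pa + l \epsilon}(H^{ps}) \,, \qquad C' = C_0 \,.
\]
We apply Lemma~\ref{lemma: counting} with $m = pd \leq -p$ and $m_0 = \lceil -Cps \rceil$. By (ii), each map $H^{\ast}(C_l) \to H^{\ast}(C_{l-1})$ factors through a group $V^{a''}(H^j)$, and by \eqref{equation: linear index} this group vanishes in degrees at most $-p$. This gives hypothesis (a). Hypothesis (b) follows from \eqref{equation: linear index} for $H^{ps}$. Hypothesis (c) follows from Theorem~\ref{theorem: SZ} applied to $H^s$ and $x$, because $pa + L\epsilon \leq pb$. We conclude that $\lfloor p \ell / \epsilon \rfloor \leq Cps$. Letting $k \to \infty$ we obtain $\epsilon \geq \ell / (Cs)$, and so
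\[
\liminf_{k \to \infty} \, \overline{\gamma}(\varphi^k) \geq \frac{\ell}{Cs} > 0 \,. \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
H.~Alizadeh and E.~Shelukhin,
\emph{Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms},
arXiv:2610.12279.

\bibitem{Allais}
S.~Allais,
\emph{On the Hofer--Zehnder conjecture on $\mathbb{C}\mathrm{P}^d$ via generating functions},
with an appendix by E.~Shelukhin, arXiv:2010.14172.

\bibitem{BHS}
L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini,
\emph{The action spectrum and $C^0$ symplectic topology},
Math. Ann. \textbf{380} (2021).

\bibitem{CGG}
E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel,
\emph{On the generic behavior of the spectral norm},
Pacific J. Math. \textbf{328} (2024).

\bibitem{CGGM}
E.~\c{C}ineli, V.~Ginzburg, B.~G\"urel and M.~Mazzucchelli,
\emph{Topics in symplectic dynamics: barcode entropy},
arXiv:2605.25965.

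\bibitem{FSZ}
M.~Fraser, S.~Sandon and B.~Zhang,
\emph{Contact non-squeezing at large scale via generating functions},
arXiv preprint (2023).

\bibitem{GG18}
V.~Ginzburg and B.~G\"urel,
\emph{Hamiltonian pseudo-rotations of projective spaces},
Invent. Math. \textbf{214} (2018).

\bibitem{GG19}
V.~Ginzburg and B.~G\"urel,
\emph{Approximate identities and Lagrangian Poincar\'e recurrence},
Arnold Math. J. \textbf{5} (2019); arXiv:1812.00299.

\bibitem{Gromov}
M.~Gromov,
\emph{K\"ahler hyperbolicity and $L_2$-Hodge theory},
J. Differential Geom. \textbf{33} (1991).

\bibitem{Hofer}
H.~Hofer,
\emph{Estimates for the energy of a symplectic map},
Comment. Math. Helv. \textbf{68} (1993).

\bibitem{Kelly}
G.~M.~Kelly,
\emph{Chain maps inducing zero homology maps},
Proc. Cambridge Philos. Soc. \textbf{61} (1965).

\bibitem{KS}
A.~Kislev and E.~Shelukhin,
\emph{Bounds on spectral norms and barcodes},
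Geom. Topol. \textbf{25} (2021).

\bibitem{KP}
B.~Kolev and M.-C.~P\'erou\`eme,
\emph{Recurrent surface homeomorphisms},
Math. Proc. Cambridge Philos. Soc. \textbf{124} (1998).

\bibitem{Pol}
L.~Polterovich,
\emph{Growth of maps, distortion in groups and symplectic geometry},
Invent. Math. \textbf{150} (2002).

\bibitem{SaZ}
D.~Salamon and E.~Zehnder,
\emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index},
Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem{Schwarz}
M.~Schwarz,
\emph{On the action spectrum for closed symplectically aspherical manifolds},
Pacific J. Math. \textbf{193} (2000).

\bibitem{Seidel}
P.~Seidel,
\emph{The equivariant pair-of-pants product in fixed point Floer cohomology},
Geom. Funct. Anal. \textbf{25} (2015).

\bibitem{Sh-HZ}
E.~Shelukhin,
\emph{On the Hofer--Zehnder conjecture},
Ann. of Math. (2) \textbf{195} (2022).

\bibitem{Sh-HS}
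E.~Shelukhin,
\emph{A symplectic Hilbert--Smith conjecture},
arXiv preprint (2024).

\bibitem{ShZ}
E.~Shelukhin and J.~Zhao,
\emph{The $\mathbb{Z}/(p)$-equivariant product-isomorphism in fixed point Floer cohomology},
J. Symplectic Geom. \textbf{19} (2021).

\bibitem{SE}
N.~E.~Steenrod and D.~B.~A.~Epstein,
\emph{Cohomology operations},
Annals of Mathematics Studies 50, Princeton University Press, 1962.

\bibitem{Theret}
D.~Th\'eret,
\emph{A complete proof of Viterbo's uniqueness theorem on generating functions},
Topology Appl. \textbf{96} (1999).

\bibitem{Traynor}
L.~Traynor,
\emph{Symplectic homology via generating functions},
Geom. Funct. Anal. \textbf{4} (1994).

\bibitem{Viterbo}
C.~Viterbo,
\emph{Symplectic topology as the geometry of generating functions},
Math. Ann. \textbf{292} (1992).

\end{thebibliography}

\end{document}
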